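\documentclass[12pt,letterpaper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\sech}{\operatorname{sech}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Finite time blow-up in 2d cubic ZK]{Finite time blow-up in the energy space\\ for the 2d cubic Zakharov--Kuznetsov equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35Q53, 35B44, 37K40, 37K45}
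\keywords{Zakharov--Kuznetsov equation, blow-up, instability of solitons, spectral property, mass-critical}

\begin{abstract}
We study the $L^2$-critical Zakharov--Kuznetsov equation $u_t+\partial_{x_1}(\Delta u+u^3)=0$ on $\R^2$. Its solitons are unstable, by a theorem of Farah, Holmer and Roudenko. For mass slightly above that of the soliton, negative energy solutions are known to blow up in finite or infinite time, but finiteness of the blow-up time has been established only for data with polynomial decay on the right. We prove that every $H^1$ solution with nonpositive energy and mass slightly above that of the soliton blows up in finite time, both forward and backward. No decay or symmetry is assumed. If the energy $E$ is negative and the excess mass is $\alpha$, the lifespan is at most $C\alpha^{1/2}|E|^{-3/2}$, and this bound is optimal. We also give an analytic proof of the spectral property of the virial operator, which had been verified numerically, so that no step of the argument uses a computer.
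\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns real-valued solutions of the cubic Zakharov--Kuznetsov (ZK) equation
\begin{equation}\label{ZK}
\begin{cases}
u_t+\partial_{x_1}(\Delta u+u^3)=0,\qquad x=(x_1,x_2)\in\R^2,\ t\in\R,\\
u(0)=u_0\in H^1(\R^2).
\end{cases}
\end{equation}
The model goes back to \cite{ZK}, where its three dimensional quadratic version describes ion-acoustic waves in a magnetized plasma. Equation \eqref{ZK} is the two dimensional counterpart of the critical generalized Korteweg--de Vries (gKdV) equation $u_t+(u_{xx}+u^5)_x=0$.

We write $(-T_-,T_+)$ for the maximal interval of existence. On this interval the mass and the energy
$$
M[u]=\int u^2,\qquad E[u]=\frac12\int|\nabla u|^2-\frac14\int u^4
$$
are constant. The scaling $u\mapsto\lam u(\lam^3t,\lam x)$ preserves both the equation and the mass. Let $Q$ be the positive radial $H^1$ solution of $-\Delta Q+Q-Q^3=0$. The \emph{solitons} are the solutions obtained from $\pm Q(x_1-t,x_2)$ by scaling and translation; they have zero energy. We denote the excess mass by
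$$
\alpha(u)=M[u]-M[Q].
$$

For the nonlinearity $u^p$ in two dimensions, de Bouard \cite{dB} showed that solitons are stable if $p<3$ and unstable if $p>3$. The critical case was settled by Farah, Holmer and Roudenko \cite{FHR}, following the gKdV work of Martel and Merle \cite{MM1}: there are data arbitrarily close to $Q$ whose solutions leave a fixed $H^1$ neighborhood of the translates of $Q$. Later work addressed what happens to such solutions.

\begin{itemize}
\item Farah, Holmer, Roudenko and Yang \cite{FHRY} proved that if $E[u_0]<0$ and $\alpha(u_0)$ is small, then $\|\nabla u(t)\|_{L^2}\to\infty$ as $t\to T_+$. Their theorem allows $T_+=\infty$.
\item Bozgan, Ghoul, Masmoudi and Yang \cite{BGMY} and Chen, Lan and Yuan \cite{CLY} classified the dynamics of data $Q+\ep_0$ with $\ep_0$ small in $H^1$ and
\begin{equation}\label{moment}
\int_{x_1>0}x_1^{k}\,\ep_0^2\,dx<1,
\end{equation}
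where $k=21$ in \cite{BGMY} and $k=100$ in \cite{CLY}. Within this class they proved that $T_+<\infty$, with a precise blow-up rate, whenever $E[u_0]\le0$ and $u$ is not a soliton.
\end{itemize}
Without \eqref{moment} the dynamics is richer: Bozgan \cite{Bo} has shown that slowly decaying tails produce a continuum of blow-up rates. For gKdV the corresponding results are \cite{Me} (finite or infinite time) and \cite{MM2,MMR} (finite time, for data decaying on the right).

Our main result is that no decay is needed for finite time blow-up in \eqref{ZK}. Recall that a nonzero $u_0$ with $E[u_0]\le0$ satisfies $\alpha(u_0)\ge0$, with equality only for solitons.

\begin{theorem}[Finite time blow-up in $H^1$]\label{T:main}
There are constants $\alpha_0,c,C>0$ with the following property. Let $u_0\in H^1(\R^2)$ satisfy
\begin{equation}\label{hyp}
E:=E[u_0]\le0\qquad\text{and}\qquad 0<\alpha:=\alpha(u_0)\le\alpha_0 .
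\end{equation}
Then the solution of \eqref{ZK} blows up in finite time in both directions: $T_+<\infty$ and $T_-<\infty$. Moreover:
\begin{enumerate}
\item[(i)] $T_\pm\ge c\,\alpha^{-1}\|\nabla u_0\|_{L^2}^{-3}$, and if $E<0$, then
\begin{equation}\label{life}
T_++T_-\le C\,\alpha^{1/2}|E|^{-3/2}.
\end{equation}
\item[(ii)] There are $\lam(t)>0$ and $z(t)\in\R^2$ such that, as $t$ tends to $T_+$ or to $-T_-$, we have $\lam(t)\to0$ and $\lam(t)u(t,\lam(t)\cdot+z(t))$ converges weakly in $H^1$ to $Q$ or to $-Q$.
\end{enumerate}
\end{theorem}

\begin{corollary}[Instability by blow-up]\label{C:main}
Let $f\in H^1(\R^2)$ satisfy $\int fQ>0$. For all sufficiently small $\tau>0$, the solution with data $Q+\tau f$ satisfies
$$
\frac{c}{\tau\int fQ}\le T_\pm\le\frac{C}{\tau\int fQ},
$$
with absolute constants $c,C>0$.
\end{corollary}

The unstable data of \cite{FHR} are of this form. The corollary and scaling show that \eqref{life} is optimal, up to the constant, for all small $\alpha>0$ and all $E<0$.

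\begin{remark}
The sign condition on the energy cannot simply be replaced by smallness, since the data $(1-\tau)Q$ give global solutions. We have not been able to remove the restriction $\alpha\le\alpha_0$, which is also present in the results quoted above. Whether all negative energy solutions of large mass blow up remains open, as far as we know.
\end{remark}

The proof has three ingredients. Write $u=\lam^{-1}(Q+\ep)((x-z)/\lam)$ and $ds=\lam^{-3}dt$.

The first is the coercivity of the virial form of \cite{FHRY}. It was checked numerically in \cite{FHRY}, used in \cite{CLY,CLY2}, and reduced to fewer numerical checks by Holmer and Roudenko \cite{HR}; a different form is certified by interval arithmetic in \cite{BGMY}. We prove it by hand in Proposition \ref{P:spec}, using only identities for $Q$ and Weinstein's positivity lemma. We deduce that the local $H^1$ norm of $\ep$ is square integrable in $s$. This deduction uses the dual problem of Martel \cite{Ma}, regularized as in Kenig--Martel \cite{KM} and \cite{FHRY,CLY}, and the two-virial scheme of Kowalczyk, Martel and Mu\~noz \cite{KMM}.

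The second is a monotonicity formula for the mass and energy of $\ep$, of the type used in \cite{Me,CMPS,MMR}. Our weight grows quadratically up to a fixed physical distance $R$ ahead of the soliton and is bounded beyond it. This makes the errors scale invariant, and the weighted quantities are finite for all $H^1$ data.

The third is the virial-type functional of \cite{MM1,FHR}, which we truncate at the same distance $R$. It contains nonlocal terms, for which pointwise decay estimates were developed in \cite{FHR}. These terms only involve $\ep$ on a horizontal strip ahead of the soliton, and we bound them by the mass and energy fluxes through a trace inequality in $x_2$. Their contribution over a time $T$ is then $O(1+T^{1/2})$, while negative energy contributes $|E|T$. Here the second space dimension is essential. (The square integrability of the trace of an $H^1$ tail also appears in \cite{Bo}, as an obstruction to one particular blow-up rate.) Zero energy needs an additional rigidity argument, in the spirit of the zero energy classification in \cite{MMR}.

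Section \ref{S:back} collects known facts. Section \ref{S:L} proves the coercivity of the virial form, and Section \ref{S:mod} sets up the decomposition around $Q$. Sections \ref{S:loc}, \ref{S:mon} and \ref{S:vir} contain the local estimate, the monotonicity formula and the virial-type estimate. The main results are proved in Section \ref{S:end}.

\smallskip
\noindent\textbf{Notation.} $\|\cdot\|$ and $(\cdot,\cdot)$ are the norm and inner product of $L^2(\R^2)$, $\partial_j$ is the derivative in the $j$th space variable, $\la y\ra=(1+|y|^2)^{1/2}$, and $m=\|Q\|^2$. Implicit constants are absolute unless a dependence is indicated.

\section{Background on the Cauchy problem and the ground state}\label{S:back}

We use the following form of the local theory; see \cite{LP}, and \cite[Section 8]{FHR} for the contraction argument in $H^1$. Each $u_0\in H^1$ generates a maximal solution $u\in C((-T_-,T_+);H^1)$, which conserves mass and energy. At a finite endpoint of the lifespan, $\|\nabla u(t)\|\to\infty$. On compact subintervals of the lifespan the solution depends continuously on $u_0$ in $H^1$, and higher Sobolev regularity of $u_0$ persists. The equation is invariant under $u\mapsto-u$ and under the reflection
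\begin{equation}\label{refl}
u(t,x_1,x_2)\mapsto u(-t,-x_1,x_2).
\end{equation}

The ground state is unique \cite{Kw}, smooth and radially decreasing, and each of its derivatives is $O(e^{-|y|})$. The Pohozaev identities read
\begin{equation}\label{poh}
\|\nabla Q\|^2=m,\qquad\int Q^4=2m .
\end{equation}
The next statement is a standard consequence of the sharp Gagliardo--Nirenberg inequality \cite{W1} and concentration compactness; see \cite[Section 2.2]{CLY2}.

\begin{lemma}\label{L:var}
For each $\eta>0$ there is $\alpha_\eta>0$ such that if $u\in H^1\setminus\{0\}$, $E[u]\le0$ and $\alpha(u)\le\alpha_\eta$, then $\|\pm\lam u(\lam\cdot+z)-Q\|_{H^1}\le\eta$ for some sign, some $\lam>0$ and some $z\in\R^2$.
\end{lemma}

\section{The linearized operator and the virial form}\label{S:L}

Set
$$
V=3Q^2,\qquad L=-\Delta+1-V,\qquad\Lambda f=f+y\cdot\nabla f .
$$
The operator $\Lambda$ is antisymmetric, and direct computation gives
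\begin{equation}\label{ids}
LQ=-2Q^3,\qquad L\Lambda Q=-2Q,\qquad(Q,\Lambda Q)=0,\qquad(Q^3,\Lambda Q)=m .
\end{equation}
The following properties are classical; see \cite{W2,Kw} and \cite[Section 3]{FHR}.

\begin{lemma}[Properties of $L$]\label{L:L}
Let $f\in H^1(\R^2)$.
\begin{enumerate}
\item[(i)] $\ker L=\operatorname{span}\{\partial_1Q,\partial_2Q\}$. Hence, by the Fredholm alternative,
$\|f\|_{H^1}\lesssim\|Lf\|_{H^{-1}}+|(f,\nabla Q)|$.
\item[(ii)] If $(f,Q)=0$, then $(Lf,f)\ge0$.
\item[(iii)] If $(f,Q^3)=0$ and $(f,\nabla Q)=0$, then $(Lf,f)\gtrsim\|f\|_{H^1}^2$.
\end{enumerate}
\end{lemma}

We need two quantitative facts about $Q$.

\begin{lemma}\label{L:six}
We have $\|Q^3-2Q\|^2<6m$.
\end{lemma}

\begin{proof}
Put $q_j=m^{-1}\int Q^j$, so that $q_2=1$, $q_4=2$ and $\|Q^3-2Q\|^2=(q_6-4)m$. In particular $q_6\ge4$, and we must show that $q_6<10$.

Multiplying the equation for $Q$ by $Q^3$ gives $3\int Q^2|\nabla Q|^2=(q_6-2)m$. Hence
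$$
(L(Q^2),Q^2)=4\int Q^2|\nabla Q|^2+2m-3q_6m=-\tfrac13(5q_6+2)m .
$$
Also $(LQ,Q^2)=-2q_5m$ and $(LQ,Q)=-4m$. Since $Q^2-q_3Q$ is orthogonal to $Q$, Lemma \ref{L:L}(ii) yields
$$
\tfrac13(5q_6+2)\le4q_3q_5-4q_3^2 .
$$
By Cauchy--Schwarz, $q_3\le\sqrt2$ and $q_5\le\sqrt{2q_6}$. As $q_6\ge4$, the function $r\mapsto4r\sqrt{2q_6}-4r^2$ increases on $[0,\sqrt2]$, so the right side is at most $8\sqrt{q_6}-8$. Thus $5q_6-24\sqrt{q_6}+26\le0$, and
$$
q_6\le\Big(\frac{12+\sqrt{14}}5\Big)^2=\frac{158+24\sqrt{14}}{25}<10,
$$
because $\sqrt{14}<23/6$.
\end{proof}

\begin{lemma}\label{L:Z}
The function $Z=y_1\Lambda Q-\frac12|y|^2\partial_1Q$ satisfies
$$
(Z,Q)=0,\qquad LZ=-2(y_1Q+\partial_1Q),\qquad(LZ,Z)\le m/4 .
$$
\end{lemma}

\begin{proof}
The first claim holds because $Z$ is odd in $y_1$. We have the commutation rules
\begin{equation}\label{comm}
L(y_1f)=y_1Lf-2\partial_1f,\qquad L(|y|^2f)=|y|^2Lf-4\Lambda f .
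\end{equation}
Since $\partial_1\Lambda Q=\Lambda\partial_1Q+\partial_1Q$, they give
$$
LZ=-2y_1Q-2\partial_1\Lambda Q+2\Lambda\partial_1Q=-2(y_1Q+\partial_1Q).
$$
As $Q$ is radial, $Z=y_1(Q+\frac12y\cdot\nabla Q)$. Averaging over angles and integrating by parts,
\begin{align*}
(Z,y_1Q)&=\tfrac12\int|y|^2\big(Q^2+\tfrac14y\cdot\nabla(Q^2)\big)=0,\\
(Z,\partial_1Q)&=\tfrac14(\Lambda Q+Q,\Lambda Q-Q)=\tfrac14\big(\|\Lambda Q\|^2-m\big).
\end{align*}
Therefore $(LZ,Z)=\frac12(m-\|\Lambda Q\|^2)$, and it remains to show that $\|\Lambda Q\|^2\ge m/2$.

By \eqref{comm}, $L(|y|^2Q)=-2|y|^2Q^3-4\Lambda Q$. Pair this with $\Lambda Q$. Since $(|y|^2Q^3,\Lambda Q)=0$ by integration by parts, we get $\|\Lambda Q\|^2=\frac12\||y|Q\|^2$. Finally,
$$
m=-(Q,y\cdot\nabla Q)\le\||y|Q\|\,\|\nabla Q\|,
$$
so $\||y|Q\|^2\ge m$ by \eqref{poh}.
\end{proof}

The virial form of \cite{FHRY} is, up to a factor $2$,
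\begin{equation}\label{H}
H(f)=(Lf,f)+2\|\partial_1f\|^2-\int y_1\partial_1V\,f^2+\frac4m\,(f,y_1Q)\,\big(f,\partial_1(Q^3)\big).
\end{equation}
As noted in \cite{HR}, the second and third terms are nonnegative, so the difficulty lies in the last one.

\begin{proposition}[Spectral property]\label{P:spec}
There is $\mu>0$ such that for all $f\in H^1(\R^2)$,
$$
H(f)\ge\mu\|f\|_{H^1}^2-\mu^{-1}\big((f,Q)^2+(f,\partial_1Q)^2\big).
$$
\end{proposition}

\begin{proof}
Since $H$ is bounded on $H^1$, it suffices to treat $f$ orthogonal to $Q$ and $\partial_1Q$. The form of $L$ is nonnegative on $\{Q\}^\perp$, which contains $f$ and $Z$. By the Cauchy--Schwarz inequality for this form and Lemma \ref{L:Z},
$$
|(f,y_1Q)|=\tfrac12|(f,LZ)|\le\frac{\sqrt m}4\,(Lf,f)^{1/2}.
$$
By Lemma \ref{L:six},
$$
\big|\big(f,\partial_1(Q^3)\big)\big|=|(\partial_1f,Q^3-2Q)|\le\sqrt{6m}\,\|\partial_1f\| .
$$
The last term of \eqref{H} is thus at most $\sqrt6\,(Lf,f)^{1/2}\|\partial_1f\|$ in absolute value. Since $y_1\partial_1V\le0$, we conclude that
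$$
H(f)\ge\Big(1-\frac{\sqrt3}2\Big)\Big((Lf,f)+2\|\partial_1f\|^2\Big).
$$
The right side controls $\|f\|_{H^1}^2$. Otherwise there are $f_k$ with $\|f_k\|_{H^1}=1$, $(Lf_k,f_k)\to0$ and $\|\partial_1f_k\|\to0$. Every weak limit of $f_k$ is an $L^2$ function independent of $y_1$, hence zero. Then $\int Vf_k^2\to0$ and $(Lf_k,f_k)\to1$, a contradiction.
\end{proof}

\section{Modulation theory near $Q$}\label{S:mod}

\begin{definition}
A solution $u$ is \emph{$\delta$-close} on an interval $I$ if there are $C^1$ functions $\lam:I\to(0,\infty)$ and $z:I\to\R^2$ such that
$$
\ep(t,y)=\lam(t)\,u\big(t,\lam(t)y+z(t)\big)-Q(y)
$$
satisfies, for all $t\in I$,
\begin{equation}\label{orth}
(\ep,Q^3)=0,\qquad(\ep,\nabla Q)=0,\qquad\|\ep\|_{H^1}\le\delta .
\end{equation}
\end{definition}

The reflection \eqref{refl} preserves this property and replaces $\ep(t,y)$ by $\ep(-t,-y_1,y_2)$. In terms of $\ep$, the conservation laws become
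\begin{align}
\alpha&=2(\ep,Q)+\|\ep\|^2,\label{mass}\\
2\lam^2E&=\|\nabla\ep\|^2-2(\ep,Q)-\int\big(3Q^2\ep^2+2Q\ep^3+\tfrac12\ep^4\big).\label{energy}
\end{align}

\begin{lemma}\label{L:mod}
Assume \eqref{hyp} with $\alpha_0$ small. Then $u$ or $-u$ is $\delta$-close on $(-T_-,T_+)$ with $\delta=C\alpha^{1/2}$, and $\lam^2|E|\lesssim\alpha$.
\end{lemma}

\begin{proof}
Lemma \ref{L:var} applies at every time. The sign is independent of $t$ by continuity, since the orbits of $Q$ and $-Q$ are at positive $L^2$ distance. At $Q$, the Jacobian of the three orthogonality conditions with respect to $(\lam,z)$ is diagonal with entries $m,m/2,m/2$. The implicit function theorem, applied as in \cite[Section 5]{FHR}, gives locally unique parameters for which these conditions hold and $\sup_t\|\ep\|_{H^1}=o(1)$ as $\alpha_0\to0$. The parameters are $C^1$ in time because $u\in C^1_tH^{-2}$. Adding \eqref{mass} and \eqref{energy},
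$$
(L\ep,\ep)+2\lam^2|E|=\alpha+O(\|\ep\|_{H^1}^3),
$$
and Lemma \ref{L:L}(iii) finishes the proof.
\end{proof}

Until the end of Section \ref{S:vir}, $u$ is any solution which is $\delta$-close on an interval $I$, with $\delta\le\delta_0$ and $\delta_0$ a small absolute constant. Introduce the time $s$ by $ds/dt=\lam^{-3}$; we regard all quantities as functions of $t$ or of $s$. With $e_1=(1,0)$ and
$$
a=\frac{\lam_s}\lam,\qquad b=(b_1,b_2)=\frac{z_s}\lam-e_1,
$$
equation \eqref{ZK} becomes
\begin{equation}\label{eps}
\ep_s=\partial_1L\ep+a\Lambda(Q+\ep)+b\cdot\nabla(Q+\ep)-\partial_1(3Q\ep^2+\ep^3).
\end{equation}
We use two local norms of $\ep$, and the size of its gradient in the original variables:
$$
n=\|e^{-|y|/4}\ep\|,\qquad N=\Big(\int(|\nabla\ep|^2+\ep^2)e^{-|y_1|/4}\Big)^{1/2},\qquad\rho=\frac{\|\nabla\ep\|}\lam .
$$
Note that $n\le N\le\delta$. Pairing \eqref{eps} with $Q^3$ and $\nabla Q$, and using \eqref{ids} and \eqref{orth}, we find
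\begin{equation}\label{par}
|a|+|b|\lesssim n,\qquad a=\frac1m\big(L\ep,\partial_1(Q^3)\big)+O(\delta n).
\end{equation}

\begin{remark}\label{R:smooth}
In proving Propositions \ref{P:loc}, \ref{P:mon} and \ref{P:vir} we may assume that $I$ is compact and that $u(t)\in H^k$ for all $k$. Indeed, on a compact interval $u$ is a limit in $C(I;H^1)$ of such solutions. They are eventually $2\delta$-close, their parameters converge uniformly, and each term in the three statements passes to the limit.
\end{remark}

\section{Local virial estimates}\label{S:loc}

\begin{proposition}\label{P:loc}
We have $\int_IN^2\,ds\lesssim\delta^2$, uniformly in $I$.
\end{proposition}

\begin{proof}
We shall fix a small $\gamma\in(0,\frac14]$, then a large $B\ge3$, and then $\delta_0$. Let
$$
\sigma(y_1)=\sech(y_1/B^2),\qquad\|f\|_\sigma^2=\int\sigma^2(|\nabla f|^2+f^2),
$$
so that $N\le\|\ep\|_\sigma$ and $\|\sigma f\|_{L^r}\lesssim_r\|f\|_\sigma$ for $2\le r<\infty$. The symbol $\cR$ stands for any quantity with
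$$
|\cR|\le\big(C_\gamma B^{-1}+C_{\gamma,B}\,\delta\big)\|\ep\|_\sigma^2 .
$$

\smallskip
\noindent\emph{Step 1: a virial estimate for $\ep$.} Let $\Phi=B^2\tanh(y_1/B^2)$. Then $\Phi'=\sigma^2$, $|\Phi|\le|y_1|$ and $|\Phi'''|\lesssim B^{-4}\sigma^2$. By \eqref{eps},
\begin{align*}
\frac d{ds}\int\Phi\ep^2={}&-\int\sigma^2\big(3(\partial_1\ep)^2+(\partial_2\ep)^2+\ep^2\big)\\
&+\int(\sigma^2V-\Phi\,\partial_1V)\ep^2+2(\Phi\ep,a\Lambda Q+b\cdot\nabla Q)\\
&+\int\big(\Phi'''-b_1\sigma^2-ay_1\sigma^2\big)\ep^2+\int(4\sigma^2Q-2\Phi\,\partial_1Q)\ep^3+\frac32\int\sigma^2\ep^4 .
\end{align*}
The second line is $O(n^2)$, uniformly in $B$. The third line is $\cR$, since
$$
|a|\int|y_1|\sigma^2\ep^2\lesssim nB^2\|\ep\|\,\|\sigma\ep\|\lesssim B^2\delta\|\ep\|_\sigma^2,\qquad
\int\sigma^2(|\ep|^3+\ep^4)\lesssim\delta\|\sigma\ep\|_{L^4}^2 .
$$
Thus, for an absolute constant $C_0$,
\begin{equation}\label{vir1}
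\frac d{ds}\int\Phi\ep^2\le-\|\ep\|_\sigma^2+C_0n^2+\cR .
\end{equation}

\smallskip
\noindent\emph{Step 2: the dual variable.} Let $G=(1-\gamma\Delta)^{-1}$ and $v=GL\ep$. The convolution kernel $k_\gamma\ge0$ of $G$ satisfies $\int k_\gamma e^{|y|}\lesssim1$. Hence
\begin{equation}\label{Gw}
\|\theta\,Gf\|\lesssim\|\theta f\|\qquad\text{for every weight $\theta>0$ with $|\nabla\log\theta|\le1$},
\end{equation}
uniformly in $\gamma$. Since
\begin{equation}\label{GL}
GL=\gamma^{-1}(1-G)+G(1-V),
\end{equation}
we get $\|v\|\lesssim\gamma^{-1}\delta$ and $\|v\|_\sigma\lesssim\gamma^{-1}\|\ep\|_\sigma$. Apply $GL$ to \eqref{eps}, substitute $L\ep=(1-\gamma\Delta)v$, and commute $L$ with $1-\gamma\Delta$. This gives
\begin{equation}\label{v}
v_s=L\partial_1v-2aGQ+\gamma G\big(\Delta V\,\partial_1v-2\operatorname{div}(\partial_1v\,\nabla V)\big)+GL\mathcal N,
\end{equation}
where $\mathcal N=a\Lambda\ep+b\cdot\nabla\ep-\partial_1(3Q\ep^2+\ep^3)$.

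Let $\chi:\R\to[0,1]$ be smooth, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put
$$
\zeta(y_1)=\chi(y_1/B),\qquad\psi(y_1)=\chi(y_1/B^2)\int_0^{y_1}\zeta^2,\qquad f=\zeta v .
$$
On the support of $\psi$ we have $\sigma\approx1$. Furthermore $|\psi|\le|y_1|$, $\psi=y_1$ for $|y_1|\le B$, and
$$
|\psi'-\zeta^2|+|\psi'''|+|\zeta'|+|\zeta''|\lesssim B^{-1}\sigma^2 .
$$
We pair each of the four terms of \eqref{v} with $2\psi v$. In integrals with an exponentially decaying coefficient, the region $|y_1|\ge B$ contributes only to $\cR$.

For the first term,
\begin{align*}
2(\psi v,L\partial_1v)&=-\int\psi'\big(3(\partial_1v)^2+(\partial_2v)^2+v^2\big)+\int\psi'''v^2+\int\partial_1(\psi V)v^2\\
&=-(Lf,f)-2\|\partial_1f\|^2+\int y_1\partial_1V\,f^2+\cR .
\end{align*}
For the second, use $GQ=Q+\gamma G\Delta Q$, the bound \eqref{Gw}, and \eqref{par} in the form $a=m^{-1}(v,(1-\gamma\Delta)\partial_1(Q^3))+O(\delta n)$. We obtain
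$$
-4a(\psi v,GQ)=-\frac4m(f,y_1Q)\big(f,\partial_1(Q^3)\big)+O(\gamma\|f\|^2)+\cR .
$$
In the third, move $G$ and the divergence onto $\psi v$ and use \eqref{Gw} with $\theta=e^{-|y|}$. The result is bounded by
$$
C\gamma\int e^{-|y|}(|\nabla v|^2+v^2)\le C\gamma\|f\|_{H^1}^2+\cR .
$$

The fourth is $\cR$. Indeed, by \eqref{Gw} and the adjoint of \eqref{GL}, the function $\xi=LG(\psi v)$ satisfies $\|\sigma^{-1}\xi\|+\|\sigma^{-1}\nabla\xi\|\le C_{\gamma,B}\|\ep\|_\sigma$. Together with $|b|\lesssim\delta$ and $\|\sigma(3Q\ep^2+\ep^3)\|\lesssim\delta\|\ep\|_\sigma$, this handles the last two terms of $\mathcal N$. For the first one write $GL\Lambda\ep=\Lambda v+[GL,\Lambda]\ep$. The commutator is bounded on $L^2$ by \eqref{GL}, because $[G,\Lambda]$ is a bounded Fourier multiplier and $[V,\Lambda]=-y\cdot\nabla V$. Since $|a|\lesssim\min(\delta,\|\ep\|_\sigma)$,
$$
|2a(\psi v,GL\Lambda\ep)|\le|a|\int|y_1\psi'|v^2+C_\gamma|a|\,\|\psi v\|\,\|\ep\|\le C_{\gamma,B}\,\delta\|\ep\|_\sigma^2 .
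$$

Altogether,
$$
\frac d{ds}\int\psi v^2\le-H(f)+C\gamma\|f\|_{H^1}^2+\cR .
$$
By \eqref{ids} and \eqref{orth}, $v$ is orthogonal to $(1-\gamma\Delta)Q$ and to $(1-\gamma\Delta)\partial_1Q$. Hence $(f,Q)^2+(f,\partial_1Q)^2\le C\gamma^2\|f\|^2+\cR$. By Proposition \ref{P:spec} we can now fix $\gamma$, independently of $B$, so that
\begin{equation}\label{vir2}
\frac d{ds}\int\psi v^2\le-\frac\mu2\|f\|_{H^1}^2+\cR .
\end{equation}

\smallskip
\noindent\emph{Step 3: conclusion.} We have
$$
L(\zeta\ep)=(1-\gamma\Delta)f+[\Delta,\zeta](\gamma v-\ep),\qquad(\zeta\ep,\nabla Q)=((\zeta-1)\ep,\nabla Q).
$$
Lemma \ref{L:L}(i) gives $\|\zeta\ep\|^2\le C\|f\|_{H^1}^2+\cR$, and therefore $n^2\le C\|f\|_{H^1}^2+\cR$. By \eqref{vir1} and \eqref{vir2}, for an absolute constant $C_1$,
$$
\frac d{ds}\Big(\int\Phi\ep^2+C_1\int\psi v^2\Big)\le-\|\ep\|_\sigma^2+\cR\le-\frac12\|\ep\|_\sigma^2,
$$
once $B$ is fixed large and then $\delta_0$ small. The quantity in parentheses is $O(\delta^2)$, and integration completes the proof.
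\end{proof}

\begin{corollary}\label{C:weak}
If $u$ is $\delta$-close on $[0,T_+)$, then $s(t)\to\infty$ and $\ep(t)\rightharpoonup0$ in $H^1$ as $t\to T_+$.
\end{corollary}

\begin{proof}
If $s$ were bounded, then $\log\lam$ would be bounded by \eqref{par}. Then $T_+=\int\lam^3ds<\infty$ with $\|\nabla u\|$ bounded, which is impossible. For $\phi\in C_c^\infty$, the function $s\mapsto(\ep,\phi)$ is square integrable by Proposition \ref{P:loc} and Lipschitz by \eqref{eps}, so it tends to zero. Since $\ep$ is bounded in $H^1$, the claim follows.
\end{proof}

\section{Monotonicity with a quadratic weight}\label{S:mon}

Fix smooth positive functions $\omega$ on $\R$ and $w$ on $(0,\infty)$, with positive derivatives, such that
\begin{gather*}
\omega(r)=e^{r/2}\ \ (r\le-1),\qquad\omega(r)=r^2\ \ (r\ge1),\\
w(r)=r^2\ \ (r\le2),\qquad w'(r)=e^{-r}\ \ (r\ge3).
\end{gather*}
For $A\ge2$ define the smooth increasing weight
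$$
W_A(y_1)=\begin{cases}\omega(y_1),&y_1\le1,\\ A^2w(y_1/A),&y_1\ge1,\end{cases}\qquad p=W_A' .
$$
Thus $W_A=y_1^2$ on $[1,2A]$. Uniformly in $A$,
\begin{equation}\label{W}
\begin{gathered}
W_A\lesssim\min(A^2,1+y_1^2),\qquad p\gtrsim e^{-|y_1|/2},\qquad|p'|\lesssim p,\\
|p''|+\frac{(p')_-^2}p\lesssim e^{-|y_1|/2}+A^{-2}p,
\end{gathered}
\end{equation}
where $(\cdot)_-$ is the negative part. The last bound uses that $p'=2$ and $p''=0$ on $[1,2A]$.

\begin{lemma}\label{L:GN}
Let $q=q(y_1)$ be smooth, positive and bounded, and let $\|\ep\|_{H^1}\le\delta\le1$. Then
$$
\int q\,(\ep^4+\ep^6)\lesssim\delta^2\int\Big(q|\nabla\ep|^2+\frac{(q')_-^2}q\,\ep^2\Big).
$$
\end{lemma}

\begin{proof}
Let $\phi=\sqrt q\,|\ep|^k$ with $k=2$ or $3$. Integrating from $+\infty$ in each variable, as in the proof of Ladyzhenskaya's inequality,
$$
\int\phi^2\le\int\sup_{y_2}\phi\,dy_1\int\sup_{y_1}\phi\,dy_2\le\int|\partial_2\phi|\int(\partial_1\phi)_- .
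$$
Both integrands on the right are at most $C|\ep|^{k-1}\big(\sqrt q\,|\nabla\ep|+q^{-1/2}(q')_-|\ep|\big)$. Apply Cauchy--Schwarz and $\|\ep^{k-1}\|\lesssim\delta$.
\end{proof}

Given a constant $R>0$, we set
$$
A=A(s)=R/\lam(s),\qquad\text{so that}\qquad A_s=-aA .
$$
With $e(\ep)=|\nabla\ep|^2-\frac12\ep^4$, define
$$
\cM=A^{-2}\int W_A\ep^2,\quad\cE=\int W_A\,e(\ep),\quad D_0=A^{-2}\int p\,\ep^2,\quad D_1=\int p\,|\nabla\ep|^2 .
$$
Lemma \ref{L:GN}, with $q=W_A$ and with $q=p$, and \eqref{W} give
\begin{gather}
0\le\cM\lesssim\delta^2,\qquad\frac12\int W_A|\nabla\ep|^2\le\cE\lesssim R^2\rho^2,\label{size}\\
\int p\,(\ep^4+\ep^6)\lesssim\delta^2(N^2+D_0+D_1).\label{nl}
\end{gather}

\begin{proposition}[Monotonicity]\label{P:mon}
There is an absolute constant $A_0\ge2$ such that if $[t_1,t_2]\subset I$ and $R\ge A_0\max_{[t_1,t_2]}\lam$, then, with $s_j=s(t_j)$,
\begin{align}
\cM(t_2)+\frac12\int_{s_1}^{s_2}D_0\,ds&\le\cM(t_1)+C\int_{s_1}^{s_2}N^2ds,\label{monM}\\
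\cE(t_2)+\frac12\int_{s_1}^{s_2}D_1\,ds&\le\cE(t_1)+C\delta^2\cM(t_1)+C\int_{s_1}^{s_2}N^2ds.\label{monE}
\end{align}
\end{proposition}

\begin{proof}
Write \eqref{eps} as
$$
\ep_s=-\partial_1(\Delta\ep+\ep^3)+(e_1+b)\cdot\nabla\ep+a\Lambda\ep+g,
$$
where $g=a\Lambda Q+b\cdot\nabla Q-\partial_1(3Q^2\ep+3Q\ep^2)$. In both $\cM_s$ and $\cE_s$, the contributions of $a\Lambda\ep$ and of $A_s$ combine into the weight $a\Omega$, where
$$
\Omega=2W_A-y_1W_A'-A\,\partial_AW_A .
$$
For $y_1\ge1$ the function $W_A(y_1)$ is homogeneous of degree two in $(y_1,A)$, so $\Omega=0$ there. For $y_1\le1$ we have $\Omega=2\omega-y_1\omega'$. Hence $|\Omega|\lesssim e^{-|y_1|/4}$, and all terms containing $\Omega$ below are $O(N^2)$.

\smallskip
\noindent\emph{Mass.} Integration by parts gives
\begin{align*}
A^2\cM_s={}&-\int p\big(3(\partial_1\ep)^2+(\partial_2\ep)^2+(1+b_1)\ep^2-\tfrac32\ep^4\big)\\
&+\int(p''+a\Omega)\ep^2+2\int W_A\,\ep g .
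\end{align*}
The last integral is $O(N^2)$ by \eqref{par}, \eqref{W}, the decay of $Q$ and Sobolev embedding. Also $\int|p''|\ep^2\lesssim N^2+D_0$, whereas $\int p\,\ep^2=A^2D_0$. With \eqref{nl}, for $A_0$ large and $\delta_0$ small, we get $\cM_s+\frac12D_0\le CN^2$. This proves \eqref{monM}.

\smallskip
\noindent\emph{Energy.} In the same way,
\begin{align*}
\cE_s={}&-\int p\big((\Delta\ep+\ep^3)^2+2|\nabla\partial_1\ep|^2\big)-(1+b_1)\int p\,e(\ep)+a\int\Omega\,e(\ep)\\
&+\int(6p\,\ep^2+p'')(\partial_1\ep)^2+2\int W_A(\nabla\ep\cdot\nabla g-\ep^3g).
\end{align*}
Let $D_2=\int p\,|\nabla^2\ep|^2$. Since $\partial_2^2\ep=(\Delta\ep+\ep^3)-\ep^3-\partial_1^2\ep$, estimate \eqref{nl} shows that the first line is at most
$$
-c_0D_2-(1-C\delta)D_1+C\delta^2D_0+CN^2
$$
for an absolute $c_0>0$. By \eqref{W},
$$
\int p\,\ep^2(\partial_1\ep)^2\le\|\ep\|_{L^4}^2\|\sqrt p\,\partial_1\ep\|_{L^4}^2\lesssim\delta^2(D_1+D_2),\qquad
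\int|p''|(\partial_1\ep)^2\lesssim N^2+A^{-2}D_1 .
$$
For the terms with $g$, put $X=\|e^{-\la y\ra/4}\ep\|_{H^2}$. The lower bound on $p$ gives $X^2\lesssim N^2+D_2$. Since $H^2(\R^2)$ is an algebra, $\|e^{\la y\ra/3}g\|_{H^1}\lesssim X+X^2$. As $W_Ae^{-\la y\ra/3}\lesssim e^{-|y_1|/8}$ and $N\le\delta$,
$$
2\Big|\int W_A(\nabla\ep\cdot\nabla g-\ep^3g)\Big|\le CN(X+X^2)\le\Big(\frac{c_0}2+C\delta\Big)D_2+CN^2 .
$$
For $A_0$ large and $\delta_0$ small it follows that $\cE_s+\frac12D_1\le C\delta^2D_0+CN^2$. Integrating and using \eqref{monM}, we obtain \eqref{monE}.
\end{proof}

\section{The virial-type functional}\label{S:vir}

As in \cite{FHR}, let
$$
F(y)=\int_{-\infty}^{y_1}\Lambda Q(r,y_2)\,dr,\qquad\kappa=(\Lambda Q,F)=\frac12\int_\R\Big(\int_\R\Lambda Q\,dy_1\Big)^2dy_2 .
$$
We have $\kappa>0$, because $\int\Lambda Q=-\int Q\ne0$. Also $(\partial_1Q,F)=-(Q,\Lambda Q)=0$, and $(\partial_2Q,F)=0$ by parity. For each multi-index $\nu$,
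\begin{equation}\label{F}
|\partial^\nu F|+|y\cdot\nabla F|\lesssim_\nu e^{-|y_2|/2}\min(1,e^{y_1/2}).
\end{equation}
Let $\varphi$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. With $A=R/\lam$ as before, define
$$
\varphi_A(y_1)=\varphi(y_1/A),\qquad\Theta=F\varphi_A,\qquad J=(\ep,\Theta),\qquad K=\lam(J-\kappa).
$$
By \eqref{F},
\begin{equation}\label{J}
|J|\lesssim A^{1/2}\delta,\qquad|K|\lesssim R .
\end{equation}

\begin{proposition}\label{P:vir}
Let $t_1,t_2,R$ be as in Proposition \ref{P:mon}, and put $\Gamma=\delta^2+R^2\rho(t_1)^2$. Then
$$
\Big|K(t_2)-K(t_1)-2\int_{t_1}^{t_2}\frac{(\ep,Q)}{\lam^2}\,dt\Big|\lesssim\Big(\frac{\Gamma\,(t_2-t_1)}R\Big)^{1/2}+R\,\Gamma .
$$
\end{proposition}

\begin{proof}
Let $D=N^2+D_0+D_1$. Propositions \ref{P:loc} and \ref{P:mon}, together with \eqref{size}, give
\begin{equation}\label{D}
\int_{s_1}^{s_2}D\,ds\lesssim\Gamma .
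\end{equation}

Set $h(y_1)=\sup_{y_2}|\ep(y_1,y_2)|$. The one dimensional Sobolev inequality gives
$$
h^2\le2\int|\ep\,\partial_2\ep|\,dy_2\le A\int\big((\partial_2\ep)^2+A^{-2}\ep^2\big)dy_2 .
$$
Since $p=2y_1$ on $[1,2A]$, it follows that $\int_1^{2A}y_1h^2\,dy_1\le AD$. By Cauchy--Schwarz,
\begin{equation}\label{trace}
\frac1A\int_A^{2A}h\,dy_1\lesssim A^{-1/2}D^{1/2},\qquad\int_1^{2A}h\,dy_1\le\big(AD\log(2A)\big)^{1/2}\lesssim AD^{1/2}.
\end{equation}

We now differentiate $J$. As $A_s=-aA$, we have $\Theta_s=aFy_1\varphi_A'$. This cancels the corresponding part of the scaling term:
$$
a(\Lambda\ep,\Theta)+(\ep,\Theta_s)=-aJ-a(\ep,\varphi_A\,y\cdot\nabla F).
$$
Using \eqref{eps}, the identity $\partial_1\Theta=\varphi_A\Lambda Q+F\varphi_A'$, and $L\Lambda Q=-2Q$, we find
$$
\lam^{-1}K_s=J_s+a(J-\kappa)=2(\ep,Q)+r_1+r_2+r_3+r_4,
$$
where
\begin{align*}
r_1&=-\big(\ep,L((\varphi_A-1)\Lambda Q)\big)+\big(a\Lambda Q+b\cdot\nabla Q,(\varphi_A-1)F\big),\\
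r_2&=-\big(\ep,L(F\varphi_A')\big)+(\ep^3,F\varphi_A'),\\
r_3&=-a(\ep,\varphi_A\,y\cdot\nabla F)-(\ep,b\cdot\nabla\Theta),\\
r_4&=(3Q\ep^2,\partial_1\Theta)+(\ep^3,\varphi_A\Lambda Q).
\end{align*}
The decay of $Q$ and \eqref{par} give $|r_1|\lesssim e^{-A/2}N$ and $|r_4|\lesssim N^2$. Since $\sup_{y_1}\int\ep^2dy_2\lesssim\delta^2$, the bounds \eqref{F} and \eqref{trace} give
$$
|r_2|\lesssim\frac1A\int_A^{2A}h\,dy_1\lesssim A^{-1/2}D^{1/2}.
$$
Splitting the integrals in $r_3$ at $y_1=1$,
$$
|r_3|\lesssim N\Big(N+\int_1^{2A}h\,dy_1\Big)\lesssim AD .
$$
Recalling that $\lam A=R$, we arrive at
$$
|K_s-2\lam(\ep,Q)|\lesssim R^{-1/2}\lam^{3/2}D^{1/2}+RD .
$$
Integrate in $s$, and use Cauchy--Schwarz, \eqref{D} and $\lam^3ds=dt$.
\end{proof}

\section{Finite time blow-up for the critical ZK equation}\label{S:end}

Assume \eqref{hyp}. By Lemma \ref{L:mod}, after a change of sign if necessary, $u$ is $\delta$-close on its whole lifespan, with
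\begin{equation}\label{small}
\delta=C\alpha^{1/2},\qquad\lam^2(|E|+\rho^2)\lesssim\alpha .
\end{equation}

\begin{lemma}\label{L:length}
Let $I\subset(-T_-,T_+)$ be a compact interval and let $\beta=|E|+\min_I\rho^2$. If $\beta>0$, then $|I|\lesssim\alpha^{1/2}\beta^{-3/2}$.
\end{lemma}

\begin{proof}
Let $\rho$ attain its minimum over $I$ at $t_1$, and let $t_2=\max I$. By the reflection \eqref{refl}, it suffices to bound $T=t_2-t_1$. Take $R=C_2(\alpha/\beta)^{1/2}$, with $C_2$ an absolute constant so large that \eqref{small} gives $R\ge A_0\max_I\lam$. Since $\rho(t_1)^2\le\beta$, Proposition \ref{P:vir} applies with $\Gamma\lesssim\alpha$.

By \eqref{energy} and the inequality $\int\ep^4\lesssim\delta^2\|\nabla\ep\|^2$,
$$
2(\ep,Q)\ge2\lam^2|E|+\tfrac12\|\nabla\ep\|^2-CN^2\ge\tfrac12\lam^2\beta-CN^2 .
$$
Moreover $\int\lam^{-2}N^2dt=\int\lam N^2ds\lesssim R\alpha$ by Proposition \ref{P:loc}. Hence Proposition \ref{P:vir} and \eqref{J} yield
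$$
\beta T\lesssim R+(\alpha T/R)^{1/2}.
$$
It follows that $T\lesssim R\beta^{-1}+\alpha R^{-1}\beta^{-2}\lesssim\alpha^{1/2}\beta^{-3/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
\emph{Step 1: negative energy.} If $E<0$, then $\beta\ge|E|$ for every $I$ in Lemma \ref{L:length}. This proves \eqref{life}. In the remaining steps we consider only positive times, which suffices by \eqref{refl}.

\smallskip
\noindent\emph{Step 2: zero energy.} Suppose that $E=0$ and $T_+=\infty$. By Corollary \ref{C:weak}, $\ep(t)\rightharpoonup0$ in $H^1$, so all terms containing $Q$ in \eqref{mass} and \eqref{energy} tend to zero. Therefore
\begin{equation}\label{limits}
\|\ep(t)\|^2\to\alpha,\qquad\|\nabla\ep(t)\|\to0\qquad(t\to\infty).
\end{equation}

Let $\ell(t)=\max_{[0,t]}\lam$. There are times $t_k\to\infty$ with $\ell(t_k)\rho(t_k)\to0$. If $\lam$ is bounded, this follows from Lemma \ref{L:length} on the intervals $[k,2k]$. If $\lam$ is unbounded, choose $t_k\to\infty$ with $\lam(t_k)=\ell(t_k)$ and use \eqref{limits}. We can thus choose $R_k$ such that
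$$
R_k\ge A_0\,\ell(t_k),\qquad R_k\to\infty,\qquad R_k\,\rho(t_k)\to0 .
$$
Put $A_k=R_k/\lam(t_k)$ and $\eta(t)=\int_{s(t)}^\infty N^2ds$. By Proposition \ref{P:loc}, $\eta(t)\to0$ as $t\to\infty$. We estimate the mass of $\ep(t_k)$ in three regions.

\emph{On the left.} Fix $t\ge0$ and take $k$ large. Apply \eqref{monE} with $R=R_k$ to the reflected solution on $[-t_k,-t]$. By \eqref{size},
$$
\int W_{R_k/\lam(t)}(-y_1)\,|\nabla\ep(t,y)|^2dy\lesssim R_k^2\rho(t_k)^2+\alpha^2+\eta(t).
$$
Let $k\to\infty$. By Fatou's lemma and Hardy's inequality on a half-line,
$$
\int_{y_1<-1}\ep(t)^2\le4\int_{y_1<-1}y_1^2\,(\partial_1\ep(t))^2\lesssim\alpha^2+\eta(t).
$$
This holds for every $t\ge0$, so
\begin{equation}\label{left}
\limsup_{k\to\infty}\int_{y_1<-1}\ep(t_k)^2\lesssim\alpha^2 .
\end{equation}

\emph{On the right.} Fix $t\ge0$ again and apply \eqref{monM} with $R=R_k$ on $[t,t_k]$. Since $A^{-2}W_A\ge1$ for $y_1\ge A$,
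$$
\int_{y_1>A_k}\ep(t_k)^2\le\frac{\lam(t)^2}{R_k^2}\int W_{R_k/\lam(t)}\,\ep(t)^2+C\eta(t).
$$
The functions $A^{-2}W_A$ are uniformly bounded and tend to zero pointwise as $A\to\infty$. So the first term on the right tends to zero as $k\to\infty$. Letting then $t\to\infty$, we get
\begin{equation}\label{right}
\int_{y_1>A_k}\ep(t_k)^2\to0 .
\end{equation}

\emph{In the middle.} Since $\sup_{y_1}\int\ep^2dy_2\le2\|\ep\|\,\|\nabla\ep\|$,
\begin{equation}\label{middle}
\int_{-1<y_1<A_k}\ep(t_k)^2\lesssim A_k\|\nabla\ep(t_k)\|=R_k\,\rho(t_k)\to0 .
\end{equation}

Adding \eqref{left}--\eqref{middle} and using \eqref{limits}, we obtain $\alpha\le C\alpha^2$. This is impossible for $0<\alpha\le\alpha_0$ with $\alpha_0$ small. Hence $T_+<\infty$.

\smallskip
\noindent\emph{Step 3: the profile.} We now know that $T_+<\infty$, so $\|\nabla u(t)\|\to\infty$ as $t\to T_+$. Since $\lam\|\nabla u\|=\|\nabla(Q+\ep)\|\approx1$, we have $\lam(t)\to0$. Corollary \ref{C:weak} gives (ii).

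\smallskip
\noindent\emph{Step 4: the lower bound.} Let $\lam_0=\lam(0)\approx\|\nabla u_0\|^{-1}$, and let $T<T_+$ be the first positive time at which $\lam$ equals $\lam_0/2$ or $2\lam_0$. Apply Proposition \ref{P:vir} on $[0,T]$ with $R=2A_0\lam_0$. Then $\Gamma\lesssim\alpha$. By \eqref{J}, $|J|\lesssim\delta$ on $[0,T]$, so $|K(T)-K(0)|\ge\kappa\lam_0/4$. Since $|(\ep,Q)|\lesssim\alpha$ by \eqref{mass}, division by $\lam_0$ gives
$$
1\lesssim\frac{\alpha T}{\lam_0^3}+\Big(\frac{\alpha T}{\lam_0^3}\Big)^{1/2}+\alpha .
$$
For $\alpha_0$ small this implies $T_+>T\gtrsim\lam_0^3/\alpha$, which completes the proof of (i).
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:main}]
For $u_0=Q+\tau f$ we have, as $\tau\to0$,
$$
\alpha=2\tau(f,Q)+O_f(\tau^2),\qquad E=-\tau(f,Q)+O_f(\tau^2),\qquad\|\nabla u_0\|^2\to m .
$$
So \eqref{hyp} holds for small $\tau>0$, and both bounds in Theorem \ref{T:main}(i) are comparable to $(\tau(f,Q))^{-1}$.
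\end{proof}

\begin{thebibliography}{99}

\bibitem{dB} A. de Bouard, \emph{Stability and instability of some nonlinear dispersive solitary waves in higher dimension}, Proc. Roy. Soc. Edinburgh Sect. A 126 (1996), 89--112.

\bibitem{Bo} F. Bozgan, \emph{Infinite-point blow-up rates for the $L^2$-critical two-dimensional Zakharov--Kuznetsov equation}, arXiv:2612.06354.

\bibitem{BGMY} F. Bozgan, T.-E. Ghoul, N. Masmoudi and K. Yang, \emph{Blow-up dynamics for the $L^2$ critical case of the 2D Zakharov--Kuznetsov equation}, arXiv:2406.06568.

\bibitem{CLY} G. Chen, Y. Lan and X. Yuan, \emph{On the near soliton dynamics for the 2D cubic Zakharov--Kuznetsov equations}, arXiv:2407.00300.

\bibitem{CLY2} G. Chen, Y. Lan and X. Yuan, \emph{Nonexistence of minimal mass blow-up solution for the 2D cubic Zakharov--Kuznetsov equation}, arXiv:2412.02131.

\bibitem{CMPS} R. C\^ote, C. Mu\~noz, D. Pilod and G. Simpson, \emph{Asymptotic stability of high-dimensional Zakharov--Kuznetsov solitons}, Arch. Ration. Mech. Anal. 220 (2016), 639--710.

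\bibitem{FHR} L. G. Farah, J. Holmer and S. Roudenko, \emph{Instability of solitons in the 2d cubic Zakharov--Kuznetsov equation}, Fields Inst. Commun. 83 (2019), 295--371; arXiv:1711.05907.

\bibitem{FHRY} L. G. Farah, J. Holmer, S. Roudenko and K. Yang, \emph{Blow-up in finite or infinite time of the 2D cubic Zakharov--Kuznetsov equation}, arXiv:1810.05121.

\bibitem{HR} J. Holmer and S. Roudenko, \emph{Spectral property for the 2D Zakharov--Kuznetsov equation}, arXiv:2605.27341.

\bibitem{KM} C. E. Kenig and Y. Martel, \emph{Asymptotic stability of solitons for the Benjamin--Ono equation}, Rev. Mat. Iberoam. 25 (2009), 909--970.

\bibitem{KMM} M. Kowalczyk, Y. Martel and C. Mu\~noz, \emph{Soliton dynamics for the 1D NLKG equation with symmetry and in the absence of internal modes}, J. Eur. Math. Soc. 24 (2022), 2133--2167.

\bibitem{Kw} M. K. Kwong, \emph{Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\R^n$}, Arch. Ration. Mech. Anal. 105 (1989), 243--266.

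\bibitem{LP} F. Linares and A. Pastor, \emph{Well-posedness for the two-dimensional modified Zakharov--Kuznetsov equation}, SIAM J. Math. Anal. 41 (2009), 1323--1339.

\bibitem{Ma} Y. Martel, \emph{Linear problems related to asymptotic stability of solitons of the generalized KdV equations}, SIAM J. Math. Anal. 38 (2006), 759--781.

\bibitem{MM1} Y. Martel and F. Merle, \emph{Instability of solitons for the critical generalized Korteweg--de Vries equation}, Geom. Funct. Anal. 11 (2001), 74--123.

\bibitem{MM2} Y. Martel and F. Merle, \emph{Blow up in finite time and dynamics of blow up solutions for the $L^2$-critical generalized KdV equation}, J. Amer. Math. Soc. 15 (2002), 617--664.

\bibitem{MMR} Y. Martel, F. Merle and P. Rapha\"el, \emph{Blow up for the critical generalized Korteweg--de Vries equation. I: Dynamics near the soliton}, Acta Math. 212 (2014), 59--140.

\bibitem{Me} F. Merle, \emph{Existence of blow-up solutions in the energy space for the critical generalized KdV equation}, J. Amer. Math. Soc. 14 (2001), 555--578.

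\bibitem{W1} M. I. Weinstein, \emph{Nonlinear Schr\"odinger equations and sharp interpolation estimates}, Comm. Math. Phys. 87 (1983), 567--576.

\bibitem{W2} M. I. Weinstein, \emph{Modulational stability of ground states of nonlinear Schr\"odinger equations}, SIAM J. Math. Anal. 16 (1985), 472--491.

\bibitem{ZK} V. E. Zakharov and E. A. Kuznetsov, \emph{On three-dimensional solitons}, Sov. Phys. JETP 39 (1974), 285--286.

\end{thebibliography}

\end{document}
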